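\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\oO}{\overline{\Omega}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\wn}[1]{[\![#1]\!]}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Local exact controllability of the thin-film equation]
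{Local exact controllability of the thin-film equation\\ and of its contact line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the thin-film equation with linear mobility and zero contact angle, a degenerate fourth-order free-boundary problem, driven by a source supported in a small open set. We prove that, in any dimension and in any time, it is locally exactly controllable to every smooth non-degenerate trajectory whose wet region meets this set. Both the height of the film and its contact line reach their targets. The best previous result known to us concerns the one-dimensional equation linearized at the self-similar solution. The proof rests on a new Carleman inequality, with a weight that behaves like the power $5/4$ of the distance to the contact line. From it, we obtain controls of high regularity for the linearized system, and we conclude by local inversion.
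\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}

Let $d\geq1$ be an integer, let $T>0$ and let $\omega\subset\R^d$ be a non-empty open set, with characteristic function $\chi_\omega$. We consider the following free-boundary problem for a function $h=h(t,x)\geq0$, with $0\leq t\leq T$:
\begin{equation}\label{TF}
\begin{cases}
h_t+\nabla\cdot(h\nabla\Delta h)=\chi_\omega v &\text{in } \Om(t):=\{h(t,\cdot)>0\},\\
h=0,\quad \nabla h=0,\quad V=\nu\cdot\nabla\Delta h &\text{on } \partial\Om(t),\\
h|_{t=0}=h_0 &\text{in } \R^d.
\end{cases}
\end{equation}
Here, $v$ is the control, $\nu$ is the outward normal and $V$ is the normal velocity of $\partial\Om(t)$.

Physically, $h$ is the thickness of a droplet lying on a flat solid, $\Om(t)$ is the wet region and $\partial\Om(t)$ is the contact line. If liquid is injected or removed through $\omega$ at rate $v$ and $U$ is the horizontal velocity, the mass balance reads $h_t+\nabla\cdot(hU)=\chi_\omega v$. For small slopes, surface tension produces the pressure $-\Delta h$, and {\it Darcy's law} gives $U=\nabla\Delta h$. The boundary conditions say that the liquid wets the solid completely and that the contact line moves with it. For $d=1$, this is the lubrication limit of the Hele-Shaw flow~\cite{GO}.

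The theory of weak solutions began with Bernis and Friedman~\cite{BF}. Solutions that are smooth up to the contact line were constructed by Giacomelli, Kn\"upfer and Otto~\cite{GKO} for $d=1$, and by John~\cite{John} and Seis~\cite{Seis} in higher dimensions. The basic example, with $v=0$, is the self-similar solution~\cite{SH,FB}
\begin{equation}\label{SH}
h_*(t,x)=\frac{(t+1)^{-d/(d+4)}}{8(d+2)(d+4)}\Big[\big(R^2-(t+1)^{-2/(d+4)}|x|^2\big)^+\Big]^2,\qquad R>0.
\end{equation}

The controllability of uniformly parabolic equations is well understood; see~\cite{FI,LR} for the second order and~\cite{GK} for the fourth order. For free boundaries of the Stefan kind, there are local results in dimension one~\cite{BFS} and, with surface tension, near a flat equilibrium in a two-dimensional strip~\cite{GM}. In these problems, the diffusion does not degenerate on the free boundary.

The work closest to ours is that of Geshkovski~\cite{G}. He proved the null controllability of the thin-film equation for $d=1$, after linearization at~\eqref{SH}, by means of its explicit spectrum. The nonlinear problem was left open there, even for this dimension and this target.

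For $d\geq2$, there is a reason to doubt that the result holds. The linearization of~\eqref{TF} is essentially the square of a second-order operator $L$, as observed for~\eqref{SH} in~\cite{MS,Seis}. Near the contact line, $L$ is of the Grushin type, and heat equations of this type may need a minimal control time or fail to be null-controllable~\cite{BCG,Koenig}. In fact, the analogue of our theorem for the porous medium equation is false; see Section~\ref{comments}. Powers of some model Grushin operators have been controlled by spectral methods~\cite{JW}, but here the coefficients and the domain depend on time and have no symmetry.

Let us specify the states and the solutions that we consider.

\begin{definition}
A {\it droplet of class $C^m$} is a function $h:\R^d\to[0,\infty[$ such that $D=\{h>0\}$ is a non-empty bounded connected open set of class $C^m$, $\sqrt h\in C^m(\overline D)$ and $\nabla\sqrt h\neq0$ on $\partial D$. Another droplet $h_0$ is {\it $\eta$-close to $h$ in $C^N$} if there is a diffeomorphism $\Theta$ from $\overline D$ onto the support of $h_0$ with
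$$
\|\Theta-\mathrm{Id}\|_{C^N(\overline D)}+\|\sqrt{h_0}\circ\Theta-\sqrt h\|_{C^N(\overline D)}\leq\eta.
$$
\end{definition}

\begin{definition}
For $m\geq4$, a pair $(h,v)$ is a {\it solution of class $C^m$} if the following holds:
\begin{itemize}
\item[(i)] Each $h(t,\cdot)$ is a droplet. There are a smooth bounded open set $\Om$ and embeddings $X(t,\cdot):\oO\to\R^d$, with $X(t,\Om)=\Om(t)$, such that $X$ and $\sqrt h\circ X$ belong to $C^1([0,T];C^m(\oO))$.
\item[(ii)] $v\in C^0([0,T];C^m(\R^d))$ has compact support in $\{(t,x):0\leq t\leq T,\ x\in\omega\cap\Om(t)\}$.
\item[(iii)] The first two lines of~\eqref{TF} hold pointwise.
\end{itemize}
It is a {\it smooth trajectory} if $X$ and $\sqrt h\circ X$ can be taken in $C^\infty([0,T]\times\oO)$.
\end{definition}

We can now state the main theorem.

\begin{theorem}\label{main}
Let $(\bar h,\bar v)$ be a smooth trajectory whose wet region meets $\omega$ at some time in $[0,T]$. For every $m\geq4$, there exist $N$, $\eta_0>0$ and $C$ with the following property. If a droplet $h_0$ is $\eta$-close to $\bar h(0,\cdot)$ in $C^N$ and $\eta\leq\eta_0$, then \eqref{TF} has a solution $(h,v)$ of class $C^m$ such that
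$$
h(0,\cdot)=h_0,\qquad h(T,\cdot)=\bar h(T,\cdot)\ \text{ in }\R^d,\qquad \sup_{[0,T]}\|v-\bar v\|_{C^m}\leq C\eta.
$$
In particular, the two contact lines coincide at time $T$.
\end{theorem}

When the masses agree, it suffices to redistribute the liquid inside $\omega$:

\begin{corollary}\label{mass}
If $\bar v=0$ and $\int h_0=\int\bar h(0,\cdot)$, then, for suitable $N$ and $\eta_0$, the target can be reached with a control such that $\int_\omega v(t,x)\,dx=0$ for all $t$.
\end{corollary}

\begin{remark}
We know of no earlier controllability result for the nonlinear problem~\eqref{TF}, nor for its linearizations with $d\geq2$. Nothing is assumed on the shape or the topology of the wet region. The theorem applies to~\eqref{SH}, which settles the problem left open in~\cite{G}, and to the smooth solutions near~\eqref{SH} found in~\cite{Seis}.

It also allows one to stop a droplet. Assume that $0\in\omega$ and take the radial solution to $\Delta\bar h=1$ in $0<|x|\leq R$ with $\bar h=|\nabla\bar h|=0$ on $|x|=R$. After a smooth positive modification near $0$, it is a stationary smooth trajectory, with $\bar v=\nabla\cdot(\bar h\nabla\Delta\bar h)$. Every nearby droplet can thus be brought exactly to this state and kept there.
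\end{remark}

We follow the strategy used by Fern\'andez-Cara, L\'imaco, Thamsten and Menezes~\cite{FLTM} for heat equations with gradient-dependent diffusion. A control of the linearized system that is a cut-off of an adjoint state inherits the regularity of this state and passes it on to the controlled solution. With enough regularity, even top-order nonlinear terms become perturbations. The control problem can then be written as an equation
\begin{equation}\label{eqH}
H(w,u)=(0,w_0),\qquad (w,u)\in Y,
\end{equation}
in weighted spaces, and solved by local inversion.

The main new ingredient is the Carleman inequality that starts this argument. As Le Rousseau and Robbiano did for the bi-Laplacian~\cite{LRR}, we split the operator into two second-order factors, which here involve a half-derivative in time. As in~\cite{CMV}, we use power weights and a Hardy-type term near the boundary. The exponent $5/4$ is large enough to make a certain quadratic form positive, and small enough to let us freeze the coefficients in time.

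The paper is organized in this way:
\begin{itemize}
\item \textbf{The linearized system.} Section~\ref{linear} contains the Carleman inequalities and the construction of regular controls.
\item \textbf{Local inversion.} In Section~\ref{nonlinear}, we fix the free boundary and prove Theorem~\ref{main} and Corollary~\ref{mass}.
\item \textbf{Comments.} Section~\ref{comments} discusses limitations and open questions. The longer computations are in the appendices.
\end{itemize}

The norm of $L^2(\Om)$ is denoted by $\|\cdot\|$, and $\nabla^jw$ is the array of the derivatives of order $j$. Composition is taken in the space variable, at fixed time. The positive constants $c$ and $C$ may depend on the trajectory, on $\omega$ and on regularity indices, but never on the parameters $s$ and $\mu$ or on the time interval $I$ that appear below.

\section{Study of the linearized problem}\label{linear}

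Until Section~\ref{proofmain}, we assume that $\omega$ meets $\Om:=\{\bar h(T,\cdot)>0\}$, and we fix open balls $\omega_0\subset\subset\omega_1\subset\subset\omega\cap\Om$. Let $\Psi$ be a smooth parametrization of the wet region of $\bar h$ with $\Psi(T,\cdot)=\mathrm{Id}$. We set
$$
\bar q:=\sqrt{\bar h},\qquad \bar Q:=\bar q\circ\Psi,\qquad p:=\bar q(T,\cdot),\qquad \varrho:=\bar Q\,|\det\nabla\Psi|.
$$
A smooth function that vanishes on $\partial\Om$ is a smooth multiple of $p$. In particular, $\bar Q/p$ and $\varrho/p$ are smooth and positive in $[0,T]\times\oO$.

For $q=\sqrt h$, the PDE in~\eqref{TF} becomes
\begin{equation}\label{eqq}
q_t+G(q)=\frac{v}{2q},\qquad G(q):=\tfrac12q\,\Delta^2(q^2)+\nabla q\cdot\nabla\Delta(q^2).
\end{equation}
If $v$ vanishes near the contact line, then \eqref{eqq} reads $q_t+\nabla\Delta h\cdot\nabla q=0$ on this line, which is the condition on $V$. A direct computation gives
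$$
G'(\bar q)w=\Delta\big(\bar q\,\Delta(\bar qw)\big)-(\Delta\bar q)\,\Delta(\bar qw)+\nabla\Delta\bar h\cdot\nabla w+\tfrac12(\Delta^2\bar h)\,w.
$$
Let $L(t)$ be the pull-back to $\Om$ of the operator $w\mapsto-\Delta(\bar q(t,\cdot)w)$, and let $L:=L(T)$. Thus,
$$
Lw=-\Delta(pw).
$$
The pull-back of $\partial_t+G'(\bar q)$ is
\begin{equation}\label{defP}
\cP w=w_t+L(t)^2w+aL(t)w+b\cdot\nabla w+b_0w,
\end{equation}
with smooth coefficients. The field $b=(\nabla\Psi)^{-1}\big((\nabla\Delta\bar h)\circ\Psi-\Psi_t\big)$ is tangent to $\partial\Om$, by the condition on $V$. No boundary condition is imposed on $w$.

Let us write $Jw:=(w,\nabla w,p\nabla^2w)$, and let $\cD$ be the class of the operators $w\mapsto\mathsf a\cdot Jw$ with $\mathsf a$ smooth in $[0,T]\times\oO$. Then $L(\cdot)\in\cD$. On $\cH:=L^2(\Om,p\,dy)$, we use the uniformly equivalent scalar products $(w,\phi)_t:=\int_\Om\varrho(t,\cdot)\,w\bar\phi$, with norms $|\cdot|_t$. The operator $L(t)$ is symmetric for $(\cdot,\cdot)_t$, and
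\begin{equation}\label{duality}
\frac{d}{dt}(w,\phi)_t=(\cP w,\phi)_t-(w,\cP^*\phi)_t,
\end{equation}
where
$$
\cP^*\phi:=-\phi_t+L(t)^2\phi+L(t)(a\phi)-\varrho^{-1}\nabla\cdot(\varrho\,b\,\phi)+(b_0-\varrho_t/\varrho)\phi.
$$
Since $b$ is tangent, $b\cdot\nabla\varrho/\varrho$ is smooth. Hence $\cP$ and $\cP^*$ are of the form $\pm\partial_t+L(t)^2+B$ with $B\in\cD$.

For each integer $k\geq0$, let $E_k$ be the closure of $C^\infty(\oO)$ for the norm
$$
\|w\|_k^2:=\sum_{|\alpha|\leq2k+1}\big\|p^{(|\alpha|-k)^+}D^\alpha w\big\|^2.
$$
Note that $C^{2k+1}(\oO)\subset E_k\subset H^k(\Om)$. The next lemma is in the spirit of Baouendi and Goulaouic~\cite{BG}.

\begin{lemma}\label{spaces}
The following holds, uniformly in $t\in[0,T]$:
\begin{itemize}
\item[(a)] The operators in $\cD$ are bounded from $E_{k+1}$ to $E_k$. The operators $\nabla^2$, $p\nabla^3$ and $p^2\nabla^4$ are bounded from $E_{k+2}$ to $E_k$.
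\item[(b)] If $k>d/2$, then $E_k$ is an algebra and, for every smooth function $A$, the mapping $z\mapsto A(t,\cdot,z)$ is Lipschitz-continuous from bounded sets of $(E_k)^l$ to $E_k$.
\item[(c)] If $w\in C^1(\oO)\cap C^\infty(\Om)$ and $p\nabla^2w$ is bounded, then $\|Jw\|_\cH\leq C\|L(t)w\|_\cH$.
\item[(d)] $L(t)$ is positive definite and essentially self-adjoint on $C^\infty(\oO)$, and $E_k$ is the domain of $L(t)^{k+1/2}$, with equivalent norms.
\end{itemize}
\end{lemma}

For a compact interval $I\subset[0,T]$, we set $W_k(I):=L^2(I;E_{k+2})\cap H^1(I;E_k)\cap C^0(I;E_{k+1})$, with the sum of the three norms.

\begin{proposition}\label{wellposed}
Let $B\in\cD$, $k\geq0$ and $I=[t_0,t']\subset[0,T]$. For any $f\in L^2(I;E_k)$ and $w_0\in E_{k+1}$, the problem
$$
w_t+L(t)^2w+Bw=f,\qquad w(t_0)=w_0
$$
has a unique solution in $W_k(I)$, and
\begin{equation}\label{maxreg}
\|w\|_{W_k(I)}\leq C\big(\|w_0\|_{k+1}+\|f\|_{L^2(I;E_k)}\big).
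\end{equation}
If $f=0$, the solution operator extends to $w_0\in\cH$ and, for all $j$, $\alpha$ and $t>t_0$,
\begin{equation}\label{smoothing}
\|w(t)\|_\cH\leq C\|w_0\|_\cH,\qquad \sup_{\oO}|\partial_t^jD^\alpha w(t,\cdot)|\leq C_{j,\alpha}(t-t_0)^{-N_{j,\alpha}}\|w_0\|_\cH.
\end{equation}
The same holds for the backward problem, after reversing time.
\end{proposition}

These two results are proved in Appendix~\ref{appA}. We now introduce the weight.

\begin{lemma}
There exists $\psi\in C^\infty(\oO)$ with $\psi>0$ in $\Om$, $\psi=p$ near $\partial\Om$ and $\nabla\psi\neq0$ in $\oO\setminus\omega_0$.
\end{lemma}

\begin{proof}
By~\cite[Lemma~1.1]{FI}, there is a smooth $\psi_0$, positive in $\Om$ and zero on $\partial\Om$, with no critical point in $\oO\setminus\omega_0$. After multiplication by a constant, $\psi_0\geq p$. Take $r>0$ so small that $\nabla p\cdot\nabla\psi_0>0$ in $\{p\leq r\}$. Let $\theta$ be smooth and nondecreasing, with $\theta=0$ in $[0,r/2]$ and $\theta=1$ in $[r,\infty[$. Then $\psi:=p+\theta(p)(\psi_0-p)$ satisfies $\nabla p\cdot\nabla\psi>0$ in $\{p\leq r\}$ and equals $\psi_0$ elsewhere.
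\end{proof}

For $\lambda>0$, we set
$$
\varphi(y):=\int_0^{\psi(y)}r^{1/4}e^{\lambda r}\,dr.
$$
The following inequality is the core of the paper. Its proof is given in Appendix~\ref{appB}.

\begin{proposition}\label{elliptic}
There exist $\lambda$ and $C$ such that, for all large $s$, all $\mu\in\mathbb C$ with $|\Re\mu|\leq|\Im\mu|$ and all $w\in C^\infty(\oO;\mathbb C)$,
\begin{equation}\label{carl1}
s^{4/5}\|e^{s\varphi}w\|_\cH+s^{-1/2}\|e^{s\varphi}Jw\|_\cH\leq C\|e^{s\varphi}(L-\mu)w\|_\cH+e^{Cs}\|w\|_{H^1(\omega_0)}.
\end{equation}
\end{proposition}

We fix this $\lambda$ and write $\wn{\phi}^2:=\int_\R\|e^{s\varphi}\phi(t)\|_\cH^2\,dt$.

\begin{proposition}\label{parabolic}
For all large $s$ and all $\phi\in C^\infty(\R\times\oO)$ supported in $[T-s^{-5/9},T]\times\oO$,
\begin{equation}\label{carl2}
s^{8/5}\wn{\phi}\leq C\wn{\cP^*\phi}+e^{Cs}\|\phi\|_{H^3(\R\times\omega_0)}.
\end{equation}
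\end{proposition}

\begin{proof}
We have $L(t)-L=\mathsf a_0(t,\cdot)\cdot J$, where $\mathsf a_0$ is smooth and vanishes at $t=T$. Extend $\mathsf a_0$ smoothly to $t\in\R$, take $\vartheta\in C_c^\infty(\R)$ with $\vartheta=1$ in $[-1,1]$ and put
$$
\mathsf a:=\vartheta\big(s^{5/9}(t-T)\big)\,\mathsf a_0,\qquad \tilde L:=L+\mathsf a\cdot J.
$$
Then $|\mathsf a|\leq Cs^{-5/9}$, $|\mathsf a_t|\leq C$ and $\tilde L^2\phi=L(t)^2\phi$.

Let $\cM:=i(1-\partial_t)^{1/2}$ be the Fourier multiplier in time with symbol $\mu(\tau)=i\sqrt{1-i\tau}$, where we take the principal root. Note that $|\Re\mu(\tau)|\leq|\Im\mu(\tau)|$ and $\cM^2=\partial_t-1$. From the formula $\sqrt\zeta=(2\sqrt\pi)^{-1}\int_0^\infty(1-e^{-r\zeta})r^{-3/2}\,dr$, valid for $\Re\zeta>0$, we get
$$
[\mathsf a,\cM]z(t)=\frac{i}{2\sqrt\pi}\int_0^\infty\big(\mathsf a(t+r)-\mathsf a(t)\big)\,z(t+r)\,e^{-r}r^{-3/2}\,dr.
$$
This commutator is therefore bounded in $L^2(\R)$, uniformly in $y$ and $s$. Consequently,
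\begin{equation}\label{comm}
\wn{[\tilde L,\cM]\phi}\leq C\wn{J\phi}.
\end{equation}

Let $z$ be a Schwartz function of $t$ with values in $C^\infty(\oO)$. By \eqref{carl1} and Plancherel's identity,
$$
s^{4/5}\wn{z}+s^{-1/2}\wn{Jz}\leq C\wn{(L\pm\cM)z}+e^{Cs}\|z\|_{L^2(\R;H^1(\omega_0))}.
$$
Since $5/9>1/2$, we can replace $L$ by $\tilde L$ here when $s$ is large. We use this inequality for $z=\phi$ with the sign $+$, and then for $z=(\tilde L+\cM)\phi$ with the sign $-$. This yields
$$
s^{8/5}\wn{\phi}+s^{3/10}\wn{J\phi}\leq C\wn{(\tilde L-\cM)(\tilde L+\cM)\phi}+e^{Cs}\|\phi\|_{H^3(\R\times\omega_0)}.
$$
Finally,
$$
(\tilde L-\cM)(\tilde L+\cM)\phi=-\phi_t+L(t)^2\phi+\phi+[\tilde L,\cM]\phi.
$$
By~\eqref{comm}, this differs from $\cP^*\phi$ by a term of norm at most $C\wn{J\phi}$, which is absorbed on the left.
\end{proof}

We can now construct regular controls. From here on, all functions in Sections~\ref{linear} and~\ref{nonlinear} are real-valued.

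\begin{theorem}\label{onestep}
Let $k\geq0$. There exist $K,s_*>0$ such that the following holds for every $s\geq s_*$ and every interval $I=[t_0,t_0+s^{-4/7}]\subset[T-s^{-5/9},T]$. For any $w_0\in E_{k+1}$, there is a smooth control $u$, compactly supported in $\operatorname{int}I\times\omega_1$, such that the solution to $\cP w=u$, $w(t_0)=w_0$ satisfies
\begin{equation}\label{step}
\|w\|_{W_k(I)}+\sup_I\|u\|_k\leq e^{Ks}\|w_0\|_{k+1},\qquad \|w(t_0+s^{-4/7})\|_{k+1}\leq e^{-s}\|w_0\|_{k+1}.
\end{equation}
\end{theorem}

\begin{proof}
Put $\delta:=s^{-4/7}/8$, $t':=t_0+7\delta$ and $\mathcal O:=\,]t_0+\delta,t_0+5\delta[\,\times\,\omega_0$. Let $\mathcal S$ be the space of the solutions to $\cP^*\phi=0$ in $[t_0,t']$ with $\phi(t')\in\cH$. By~\eqref{smoothing}, for every $j$,
\begin{equation}\label{adjsmooth}
\|\phi\|_{C^j([t_0,t_0+6\delta]\times\oO)}\leq s^{C_j}\|\phi(t')\|_\cH\qquad\forall\phi\in\mathcal S.
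\end{equation}

\textsc{Part 1: Observability.} Let $\chi\in C_c^\infty(]t_0+\delta,t_0+5\delta[)$ satisfy $\chi=1$ in $[t_0+2\delta,t_0+4\delta]$ and $|\chi^{(j)}|\leq C_j\delta^{-j}$. Let
$$
g(t):=\exp\big(-(3+\max\varphi)\,s\,(t-t_0-3\delta)^2/\delta^2\big).
$$
We apply \eqref{carl2} to $\chi g\phi$, with $\phi\in\mathcal S$. One has $\cP^*(\chi g\phi)=-(\chi g)'\phi$, and $|g'|\leq Cs^{11/7}g$ on the support of $\chi$. Since $11/7<8/5$, the term containing $g'$ is absorbed and
$$
\wn{\chi g\phi}\leq\wn{\chi'g\phi}+e^{Cs}\|\phi\|_{H^3(\mathcal O)}.
$$
We estimate the three terms.
\begin{itemize}
\item For $|t-t_0-3\delta|\leq\delta s^{-1/2}$, we have $\chi ge^{s\varphi}\geq c$. By~\eqref{smoothing}, $\wn{\chi g\phi}\geq s^{-C}\|\phi(t_0)\|_\cH$.
\item On the support of $\chi'$, we have $ge^{s\varphi}\leq e^{-3s}$. Hence $\wn{\chi'g\phi}\leq s^Ce^{-3s}\|\phi(t')\|_\cH$.
\item By interpolation between $L^2(\mathcal O)$ and $H^6(\mathcal O)$, after rescaling time, and by~\eqref{adjsmooth}, we have $\|\phi\|_{H^3(\mathcal O)}\leq s^C\|\phi\|_{L^2(\mathcal O)}^{1/2}\|\phi(t')\|_\cH^{1/2}$.
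\end{itemize}
Let $\chi_1\in C_c^\infty(]t_0,t_0+6\delta[\,\times\,\omega_1)$ be nonnegative and equal to $1$ in $\mathcal O$, with derivatives bounded by powers of $s$. By Young's inequality, there is $C_1$ such that, for large $s$,
\begin{equation}\label{obs}
|\phi(t_0)|_{t_0}^2\leq\pi(\phi,\phi),\quad\text{where}\quad
\pi(\phi,\tilde\phi):=e^{C_1s}\int_{t_0}^{t'}(\chi_1\phi,\tilde\phi)_t\,dt+e^{-4s}\big(\phi(t'),\tilde\phi(t')\big)_{t'}.
\end{equation}

\textsc{Part 2: The control.} The form $\pi$ makes $\mathcal S$ a Hilbert space. By~\eqref{obs} and the Riesz theorem, there is $\phi\in\mathcal S$ with
$$
\pi(\phi,\tilde\phi)=\big(w_0,\tilde\phi(t_0)\big)_{t_0}\quad\forall\tilde\phi\in\mathcal S,\qquad \pi(\phi,\phi)\leq|w_0|_{t_0}^2.
$$
We take $u:=-e^{C_1s}\chi_1\phi$. Then \eqref{duality} gives $w(t')=e^{-4s}\phi(t')$. Therefore,
$$
|\phi(t')|_{t'}\leq e^{2s}|w_0|_{t_0},\qquad |w(t')|_{t'}\leq e^{-2s}|w_0|_{t_0}.
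$$

\textsc{Part 3: Regularity.} By~\eqref{adjsmooth}, $u$ is smooth and $\sup_I\|u\|_k\leq s^Ce^{(C_1+2)s}\|w_0\|_\cH$. With~\eqref{maxreg}, this gives the first estimate in~\eqref{step}. Since $u=0$ in $[t',t'+\delta]$, \eqref{smoothing} gives $\|w(t'+\delta)\|_{k+1}\leq s^Ce^{-2s}\|w_0\|_\cH$, and the second estimate follows.
\end{proof}

We iterate this result on shrinking intervals. This combines the schemes in~\cite{LR,Miller} with the source term method of~\cite{LTT}; see also~\cite{Marbach}. With $K$ as in Theorem~\ref{onestep}, set for $n\geq1$
$$
r:=1+\frac1{2(2K+1)},\qquad s_n:=s_1r^{n-1},\qquad t_n:=T-\sum_{j\geq n}s_j^{-4/7},\qquad I_n:=[t_n,t_{n+1}].
$$
Note that $T-t_n=s_n^{-4/7}/(1-r^{-4/7})$ and $4/7>5/9$. We can thus fix $s_1\geq\max(s_*,2)$ so large that $t_1>0$, $T-t_n\leq s_n^{-5/9}$ for all $n\geq 1$ and
\begin{equation}\label{supp}
\overline{\omega_0}\subset\Psi(t,\omega_1),\qquad\Psi(t,\overline{\omega_1})\subset\omega\qquad\forall t\in[t_1,T].
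\end{equation}
We also put $I_0:=[0,t_1]$, $s_0:=0$ and
\begin{align*}
\|f\|_F&:=\sup_{n\geq0}e^{(2K+2)s_n}\|f\|_{L^2(I_n;E_k)},\\
\|(w,u)\|_*&:=\sup_{n\geq0}e^{(K+1)s_n}\Big(\|w\|_{W_k(I_n)}+\sup_{I_n}\|u\|_k\Big).
\end{align*}

\begin{corollary}\label{nullcontrol}
If $w_0\in E_{k+1}$ and $\|f\|_F<\infty$, there exist $w\in C^0([0,T];E_{k+1})$ and $u\in C^0([0,T];E_k)$, with $u$ supported in $[t_1,T]\times\overline{\omega_1}$, such that
$$
\cP w=u+f,\qquad w(0)=w_0,\qquad\|(w,u)\|_*\leq C\big(\|w_0\|_{k+1}+\|f\|_F\big).
$$
In particular, $w(T)=0$ and $u(T)=0$.
\end{corollary}

\begin{proof}
In $I_0$, we take $u=0$. In $I_n$, $n\geq1$, we let $w$ be the sum of two functions: the controlled solution of Theorem~\ref{onestep} issued from $w(t_n)$, and the solution with right-hand side $f$ issued from $0$. Let $A_n:=e^{(2K+1)s_n}\|w(t_n)\|_{k+1}$. Since $(2K+1)s_{n+1}=(2K+3/2)s_n$, we get from \eqref{step} and~\eqref{maxreg} that
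$$
A_{n+1}\leq e^{-s_n/2}\big(A_n+C\|f\|_F\big)\leq\tfrac12A_n+C\|f\|_F.
$$
Hence $\sup_nA_n\leq C(\|w_0\|_{k+1}+\|f\|_F)$. The same estimates give
$$
\|w\|_{W_k(I_n)}+\sup_{I_n}\|u\|_k\leq e^{-(K+1)s_n}A_n+Ce^{-(2K+2)s_n}\|f\|_F,
$$
which ends the proof.
\end{proof}

\section{The local exact controllability of \eqref{TF}}\label{nonlinear}

\subsection{A general local inversion theorem}

We use the theorem of Liusternik and Graves in the following form; see~\cite{Graves,ATF}.

\begin{theorem}\label{LG}
Let $Y$ and $Z$ be Banach spaces, let $H$ map a neighborhood of $0\in Y$ into $Z$, with $H(0)=0$, and let $\Lambda\in\mathcal L(Y;Z)$ be onto. Assume that $H$ is strictly differentiable at $0$ with derivative $\Lambda$, that is, the Lipschitz constant of $H-\Lambda$ in the ball $\{\|y\|_Y\leq\epsilon\}$ tends to $0$ with $\epsilon$. Then, for every small $z\in Z$, there is $y\in Y$ with $H(y)=z$ and $\|y\|_Y\leq C\|z\|_Z$.
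\end{theorem}

\subsection{Reformulation in a fixed domain}

We describe the graph of $\sqrt h$ as a perturbation of the graph of $\bar q$. The displacement is horizontal near the contact line and vertical in the interior. This is a variant of the von Mises transformation used in~\cite{John,Seis}.

Take a neighborhood of $\partial\Om$ in $\oO$, disjoint from $\overline{\omega_1}$, in which $(\nabla\bar q)\circ\Psi\neq0$ and $\bar v\circ\Psi=0$ for all $t$. Let $\zeta\in C^\infty(\oO)$ be supported there, with $\zeta=1$ near $\partial\Om$, and let $e:=-\zeta\,(\nabla\bar q/|\nabla\bar q|^2)\circ\Psi$. To a function $w$ with $\sup_t\|w\|_{C^1}$ small, we associate
\begin{equation}\label{chart}
X:=\Psi+we,\qquad Q:=\bar Q+(1-\zeta)w,\qquad q:=Q\circ X^{-1}.
\end{equation}
The $X(t,\cdot)$ are embeddings, and $Q/p$ is a smooth positive function of $(t,y,w)$. Thus $q^2$, extended by zero, is a droplet at each time. We set
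$$
\cE[w]:=\big(q_t+G(q)\big)\circ X.
$$
Note that $\cE[0]=(\bar v/2\bar q)\circ\Psi$.

From now on, $k>m+4+d/2$ is fixed. The next lemma is proved in Appendix~\ref{appC}.

\begin{lemma}\label{quadratic}
Let $\mathcal N[w]:=\cE[w]-\cE[0]-\cP w$. There exist $c$ and $C$ such that, for all $I\subset[0,T]$ and all $w,\tilde w$ of norm at most $c$ in $W_k(I)$,
$$
\|\mathcal N[w]-\mathcal N[\tilde w]\|_{L^2(I;E_k)}\leq C\big(\|w\|_{W_k(I)}+\|\tilde w\|_{W_k(I)}\big)\|w-\tilde w\|_{W_k(I)}.
$$
\end{lemma}

Let $F$ be the space of the functions $f$ with $\|f\|_F<\infty$, and let $Z:=F\times E_{k+1}$. Let $Y$ be the space of the pairs $(w,u)\in C^0([0,T];E_{k+1}\times E_k)$ such that $u$ is supported in $[t_1,T]\times\overline{\omega_1}$ and
$$
\|(w,u)\|_Y:=\|(w,u)\|_*+\|\cP w-u\|_F<\infty.
$$
These are Banach spaces. We define
$$
H(w,u):=\big(\cE[w]-\cE[0]-u,\ w(0)\big),\qquad\Lambda(w,u):=\big(\cP w-u,\ w(0)\big).
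$$

\begin{lemma}\label{Hlemma}
The mapping $\Lambda:Y\to Z$ is continuous and onto. The mapping $H$ sends a neighborhood of $0\in Y$ into $Z$, and it is strictly differentiable at $0$ with derivative $\Lambda$.
\end{lemma}

\begin{proof}
The continuity of $\Lambda$ is built into the norms, and its surjectivity is Corollary~\ref{nullcontrol}. Moreover, $H-\Lambda=(\mathcal N[w],0)$. The weights in $\|\cdot\|_F$ are the squares of those in $\|\cdot\|_*$. Hence Lemma~\ref{quadratic}, applied in each $I_n$, gives
$$
\|\mathcal N[w]-\mathcal N[\tilde w]\|_F\leq C\big(\|(w,u)\|_Y+\|(\tilde w,\tilde u)\|_Y\big)\|(w-\tilde w,u-\tilde u)\|_Y.
$$
Since $\mathcal N[0]=0$, both claims on $H$ follow.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

We take $N:=2k+3$ and first write $h_0$ in the form~\eqref{chart}. Let $\tilde q\in C_c^\infty(\R^d)$ coincide with $\bar q(0,\cdot)$ in the initial wet region. Extend $\Theta-\mathrm{Id}$ and $\sigma:=\sqrt{h_0}\circ\Theta-\bar q(0,\cdot)$ to $\R^d$, with $C^N$ norms at most $C\eta$. For small $\eta$, the function $\tilde q_0:=(\tilde q+\sigma)\circ\Theta^{-1}$ equals $\sqrt{h_0}$ on the support of $h_0$, and $\|\tilde q_0-\tilde q\|_{C^N}\leq C\eta$.

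Consider, at $t=0$ and for each $y\in\oO$, the scalar equation
$$
\bar Q+(1-\zeta)w_0-\tilde q_0(\Psi+w_0e)=0.
$$
When $\tilde q_0=\tilde q$, it has the root $w_0=0$, and the derivative with respect to $w_0$ at this root is $1$. By the implicit function theorem, there is a solution with $\|w_0\|_{k+1}\leq C\|w_0\|_{C^N}\leq C\eta$. The sets $(\Psi+w_0e)(\Om)$ and $\{h_0>0\}$ are connected components of $\{\tilde q_0>0\}$ that intersect, so they coincide. Thus $w_0$ represents $h_0$.

By Lemma~\ref{Hlemma} and Theorem~\ref{LG}, if $\eta$ is small, \eqref{eqH} has a solution with $\|(w,u)\|_Y\leq C\eta$. In particular, $w\in C^0([0,T];C^{m+4}(\oO))$, $u\in C^0([0,T];C^m(\oO))$ and $w(T)=u(T)=0$. The coefficient of $w_t$ in $\cE[w]$ is close to $1$; see~\eqref{structure}. Hence the equation $\cE[w]=\cE[0]+u$ shows that $w\in C^1([0,T];C^m(\oO))$, with $w_t(T)=0$.

Let $q$ be given by~\eqref{chart}, and set
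$$
h:=q^2,\qquad v:=\big(2Q\,(\cE[0]+u)\big)\circ X^{-1},
$$
both extended by zero. On the supports of $\cE[0]$ and $u$, we have $X=\Psi$. In view of~\eqref{supp}, $v$ has compact support in the wet part of $[0,T]\times\omega$, and $\sup_t\|v-\bar v\|_{C^m}\leq C\eta$. Equation~\eqref{eqq} holds up to the contact line, so $(h,v)$ is a solution of class $C^m$. Finally, $w(0)=w_0$ and $w(T)=0$ mean that $h(0,\cdot)=h_0$ and $h(T,\cdot)=\bar h(T,\cdot)$.

In the general case, by continuity, $\omega$ meets the wet region at some time $T'\in\,]0,T]$. We apply the above in $[0,T']$, with $\zeta$ chosen for the whole of $[0,T]$, and we extend $w$ and $u$ by zero. Since $w$, $w_t$ and $u$ vanish at $T'$, the regularity is preserved. \qed

\subsection{Proof of Corollary \ref{mass}}

Let $(h,v)$ be the solution just constructed, with $m+4$ in place of $m$. We may assume that $T'=T$. Since $\bar v=0$, the control vanishes for $t\leq t_1$. The function $\mathsf m(t):=\int(h-\bar h)(t,x)\,dx$ satisfies $\mathsf m'=\int v\,dx$. Thus $\|\mathsf m\|_{C^1}\leq C\eta$, and $\mathsf m$ vanishes in $[0,t_1]$ and at $T$.

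Take $\theta\in C_c^\infty(\omega_0)$ with $\int\theta=1$ and put $\tilde h:=h-\mathsf m\theta$. By~\eqref{supp}, $h\geq c$ in $[t_1,T]\times\omega_0$, so $\tilde h$ has the same wet region as $h$ when $\eta$ is small. It has the same initial and final values, and it differs from $h$ only in $\omega_0$. Hence it is a solution of class $C^m$, with control $\tilde v:=\tilde h_t+\nabla\cdot(\tilde h\nabla\Delta\tilde h)$. Its mass is constant, which means that $\int\tilde v\,dx=0$. \qed

\section{Conclusions, further remarks and open questions}\label{comments}

We have shown that a source acting in an arbitrarily small part of a droplet controls, locally, its whole shape. The controls of the linearized system are available with any finite regularity, and this is why there is no restriction on $d$.

The order of the equation matters. Consider instead compactly supported solutions to the porous medium equation $h_t=\Delta(h^n)+\chi_\omega v$, with $n>1$, $d\geq2$ and $\omega=B(0,r)$. The polynomials $P_j:=(x_1+ix_2)^j$ are harmonic. Hence, if $h(T,\cdot)$ is radial,
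$$
\Big|\int h_0P_j\Big|=\Big|\int_0^T\!\!\int_\omega vP_j\Big|\leq r^j\|v\|_{L^1}\qquad\forall j\geq1.
$$
Let $h_0$ be a Barenblatt profile plus a smooth bump of mass $\epsilon$, radial about a point $(R,0,\dots,0)$ of the wet region, with $R>r$. The left-hand side is then $\epsilon R^j$. Thus the Barenblatt solution cannot be reached, however small $\epsilon>0$ is.

Our result is local and requires regular data, and the following questions are not answered here:
\begin{itemize}
\item Does it extend to the mobilities $h^n$ with $n\neq1$, or to a nonzero contact angle? The identity behind~\eqref{defP} is specific to our case.
\item Can every smooth droplet be steered to~\eqref{SH}, at least in large time?
\item Our estimates involve a cost $\exp(C\tau^{-7/4})$ on intervals of length $\tau$. What is the optimal exponent?
\end{itemize}

\appendix

\section{Proofs of Lemma \ref{spaces} and Proposition \ref{wellposed}}\label{appA}

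We use two elementary inequalities. The first one is Hardy's inequality, in its higher-order form (see for instance~\cite{CS}):
\begin{equation}\label{hardy}
\|g/p\|_{H^j}\leq C\|g\|_{H^{j+1}}\qquad\forall g\in H^{j+1}(\Om)\cap H^1_0(\Om),\quad j\geq0.
\end{equation}
The second one holds for $\sigma\geq2$ and for $w$ as in Lemma~\ref{spaces}~(c):
\begin{equation}\label{bochner}
\int_\Om p^\sigma|\nabla^2w|^2\leq C\int_\Om\big(p^\sigma|\Delta w|^2+p^{\sigma-2}|\nabla w|^2\big).
\end{equation}
To get it, multiply $|\nabla^2w|^2-|\Delta w|^2=\nabla\cdot(\nabla^2w\,\nabla w-\Delta w\,\nabla w)$ by $p^\sigma$, integrate by parts and use Young's inequality. In this appendix, it is enough to consider real functions.

\begin{proof}[Proof of Lemma~\ref{spaces}]
(a) The first assertion follows from Leibniz's rule. The operators in the second one are sums of products of two elements of $\cD$.

(b) By Leibniz's rule and induction on $|\beta|$, the norm $\|w\|_k$ is equivalent to
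$$
\sum_{|\beta|\leq k+1}\|p^{|\beta|}D^\beta w\|_{H^k}.
$$
Now, $p^{|\beta|}D^\beta[A(t,\cdot,z)]$ is a polynomial in the $p^{|\beta'|}D^{\beta'}z$ with $|\beta'|\leq|\beta|$, whose coefficients are smooth functions of $(t,y,z)$. The claim thus follows from the same properties of $H^k(\Om)$.

We prove (c) and (d) for $t=T$. For other times, the same proof applies in $\Psi(t,\Om)$ with uniform constants, and composition with $\Psi(t,\cdot)$ transforms the norms into equivalent ones.

(c) Let $f:=Lw=-p\Delta w-2\nabla p\cdot\nabla w-(\Delta p)w$. We have $\|\nabla(pw)\|^2=(f,w)_T$. By \eqref{hardy} and Poincar\'e's inequality, $\|\nabla(pw)\|$ is equivalent to $\|w\|_0$, whence
$$
\|w\|+\|p\nabla w\|\leq C\|f\|_\cH.
$$
Next, an integration by parts gives
$$
\int_\Om p^2\Delta w\,(\nabla p\cdot\nabla w)=\int_\Om p\big(|\nabla p|^2|\nabla w|^2-2(\nabla p\cdot\nabla w)^2\big)+O\big(\|p\nabla w\|^2\big).
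$$
Therefore,
$$
-\int_\Om p\,\big(f+(\Delta p)w\big)\,\nabla p\cdot\nabla w=\int_\Om p\,|\nabla p|^2|\nabla w|^2+O\big(\|p\nabla w\|^2\big).
$$
Since $|\nabla p|^2+p\geq c$, we deduce that $\|\nabla w\|_\cH\leq C\|f\|_\cH$. The equation then bounds $\|p\Delta w\|_\cH$, and \eqref{bochner} with $\sigma=3$ bounds $\|p\nabla^2w\|_\cH$.

(d) The operator $L$ is symmetric and positive definite on $C^\infty(\oO)$. It maps this space onto itself, as one sees by solving a Dirichlet problem and dividing by $p$. Hence it is essentially self-adjoint, and $C^\infty(\oO)$ is a core for all its positive powers. We know that $\|L^{1/2}w\|_\cH=\|\nabla(pw)\|$ is equivalent to $\|w\|_0$. In view of (a), it remains to show that
$$
\|w\|_{k+1}\leq C\|Lw\|_k\qquad\forall w\in C^\infty(\oO).
$$
By~\eqref{hardy} and the regularity theory for the Dirichlet Laplacian,
$$
\|w\|_{H^{k+1}}\leq C\|pw\|_{H^{k+2}}\leq C\|Lw\|_{H^k}.
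$$
Let $1\leq j\leq k+2$ and $|\alpha|=k+j-1$. The function $p\Delta D^\alpha w+D^\alpha Lw$ involves only derivatives of $w$ of order at most $k+j$. So \eqref{bochner}, applied to $D^\alpha w$ with $\sigma=2j$, gives
$$
\|p^j\nabla^2D^\alpha w\|\leq C\|p^{j-1}D^\alpha Lw\|+C\sum_{|\beta|\leq k+j}\|p^{j-1}D^\beta w\|.
$$
The first term on the right is at most $C\|Lw\|_k$, and we conclude by induction on $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{wellposed}]
For the operator $\partial_t+L(t_0)^2$, the solvability and \eqref{maxreg} follow from Lemma~\ref{spaces}~(d) and the spectral theorem. By Lemma~\ref{spaces}~(a), the operator $L(t)^2-L(t_0)^2+B$ has norm at most $C|I|^{1/2}$ from $W_k(I)$ to $L^2(I;E_k)$. A Neumann series settles the case of short intervals, and a bounded number of steps gives the general case.

Let $f=0$ and let $w_0$ be smooth. Then
$$
\frac12\frac d{dt}|w|_t^2+|L(t)w|_t^2\leq C\|Jw\|_\cH\|w\|_\cH,
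$$
and the first estimate in~\eqref{smoothing} follows from Lemma~\ref{spaces}~(c) and Gronwall's lemma.

Let $k\geq2$, $t>t_0$ and $\hat t:=(t+t_0)/2$. By~\eqref{maxreg}, at some time in $[\hat t,t]$ one has $\|w\|_k\leq C(t-t_0)^{-1/2}\|w(\hat t)\|_{k-1}$. By \eqref{maxreg} again, this bound also holds at time $t$. With $\theta:=(2k-1)/(2k+1)$, interpolation between powers of $L$ gives
$$
\|w(t)\|_k\leq C(t-t_0)^{-1/2}\|w_0\|_\cH^{1-\theta}\|w(\hat t)\|_k^\theta.
$$
The finite quantity $S:=\sup_t(t-t_0)^{(2k+1)/4}\|w(t)\|_k$ thus satisfies $S\leq C\|w_0\|_\cH^{1-\theta}S^\theta$, that is, $S\leq C\|w_0\|_\cH$. The second estimate in~\eqref{smoothing} follows from the Sobolev embedding and the equation. Data in $\cH$ are obtained by density.
\end{proof}

\section{Proof of Proposition \ref{elliptic}}\label{appB}

By complex conjugation, we can assume that $\mu=\mu_1+i\mu_2$ with $|\mu_1|\leq\mu_2$. We set
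$$
\xi:=s\psi^{1/4}e^{\lambda\psi},\qquad\kappa:=s\nabla\varphi=\xi\nabla\psi,\qquad z:=e^{s\varphi}pw,\qquad f:=e^{s\varphi}(L-\mu)w.
$$
Then $f=f_1+f_2$, where
$$
f_1:=-\Delta z-|\kappa|^2z-\mu_1z/p,\qquad f_2:=2\kappa\cdot\nabla z+(\nabla\cdot\kappa)z-i\mu_2z/p.
$$
Near $\partial\Om$, one has $z=O(p)$, $\nabla z=O(1)$ and $D^\alpha\xi=O(p^{1/4-|\alpha|})$. The integrations by parts below, when performed in $\{p>r\}$, produce boundary terms of size $O(r)$, which disappear as $r\to0$.

\medskip
\textsc{Part 1: Three identities.} We have $\|f\|_\cH^2\geq2\Re\int_\Om pf_1\bar f_2$. The terms containing $\mu$ do not contribute to the right-hand side. Indeed, $\int_\Om f_1\bar z$ is real, and $\Re[z(2\kappa\cdot\nabla\bar z+(\nabla\cdot\kappa)\bar z)]=\nabla\cdot(\kappa|z|^2)$. The other terms are
\begin{align*}
-4\Re\int_\Om p\,\Delta z\;\kappa\cdot\nabla\bar z&=\int_\Om\Big\{4p\,\nabla\kappa(\nabla z,\nabla\bar z)+4\Re\big[(\kappa\cdot\nabla z)(\nabla p\cdot\nabla\bar z)\big]-2\nabla\cdot(p\kappa)\,|\nabla z|^2\Big\},\\
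-2\Re\int_\Om p\,(\nabla\cdot\kappa)\,\Delta z\;\bar z&=\int_\Om\Big\{2p\,(\nabla\cdot\kappa)|\nabla z|^2-\Delta(p\nabla\cdot\kappa)\,|z|^2\Big\},\\
-2\int_\Om p\,|\kappa|^2\,\nabla\cdot(\kappa|z|^2)&=\int_\Om\Big\{4p\,\nabla\kappa(\kappa,\kappa)+2(\kappa\cdot\nabla p)|\kappa|^2\Big\}|z|^2.
\end{align*}
Let $\cQ_1$ be the sum of the three integrands on the right, so that $\int_\Om\cQ_1\leq\|f\|_\cH^2$.

Next, let $M:=\xi M_0$, where $M_0\in C^\infty(\oO)$ is positive and will be chosen below. We compute $\Re[(1+i)\int_\Om fM\bar z]$. The contribution of $\mu$ is $(\mu_2-\mu_1)\int_\Om M|z|^2/p$, which is nonnegative. Hence $\int_\Om\cQ_2\leq\sqrt2\int_\Om M|f||z|$, where
$$
\cQ_2:=M\big(|\nabla z|^2-|\kappa|^2|z|^2\big)-\big(\tfrac12\Delta M+\kappa\cdot\nabla M\big)|z|^2-\Im\big[\bar z\,(\nabla M+2M\kappa)\cdot\nabla z\big].
$$

Finally, the Hardy-type term
$$
\cQ_3:=-2\nabla\cdot\big(\xi\psi^{-1}|\nabla\psi|^2\,|z|^2\,\nabla\psi\big)
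$$
has zero integral. Thus $\cQ:=\cQ_1+\cQ_2+\cQ_3$ satisfies
\begin{equation}\label{upper}
\int_\Om\cQ\leq\|f\|_\cH^2+C\|f\|_\cH\Big(\int_\Om\xi^2|z|^2/p\Big)^{1/2}.
\end{equation}

Since $\nabla\kappa=\xi\big((4\psi)^{-1}+\lambda\big)\nabla\psi\otimes\nabla\psi+\xi\nabla^2\psi$, we can write $\cQ=\cQ'+\cQ''$, with
\begin{align*}
\xi^{-1}\cQ':={}&(p/\psi+4\lambda p)\big(|\nabla\psi\cdot\nabla z|^2+|\nabla\psi|^2|\kappa|^2|z|^2\big)+4p\,\nabla^2\psi(\nabla z,\nabla\bar z)+4p\,\nabla^2\psi(\kappa,\kappa)|z|^2\\
&+4\Re\big[(\nabla\psi\cdot\nabla z)(\nabla p\cdot\nabla\bar z)\big]+(M_0-2\nabla\psi\cdot\nabla p)\big(|\nabla z|^2-|\kappa|^2|z|^2\big)-2M_0\Im[\bar z\,\kappa\cdot\nabla z],\\
\cQ'':={}&-\big(\Delta(p\nabla\cdot\kappa)+\tfrac12\Delta M+\kappa\cdot\nabla M\big)|z|^2-\Im[\bar z\,\nabla M\cdot\nabla z]+\cQ_3.
\end{align*}

\medskip
\textsc{Part 2: The form near the boundary.} Given $\epsilon>0$, we take $M_0:=(2+\epsilon)|\nabla p|^2+K_0p$. The constant $K_0$ is so large that $M_0>0$ and
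\begin{equation}\label{M0}
(M_0-2\nabla\psi\cdot\nabla p)\,\mathrm{Id}+4p\nabla^2\psi\geq c\,\mathrm{Id}\quad\text{in }\oO.
\end{equation}
This is possible because $\psi=p$ and $\nabla p\neq0$ near $\partial\Om$. In that region, put $\ell:=|\nabla p|$ and $\partial_Nz:=\ell^{-1}\nabla p\cdot\nabla z$, and let $\nabla'z$ be the component of $\nabla z$ orthogonal to $\nabla p$. We define real quantities $\alpha_1$, $\alpha_2$, $\beta$ and $\gamma$ by
$$
\bar z\,\partial_Nz=|z|(\alpha_1+i\alpha_2),\qquad\alpha_1^2+\alpha_2^2=|\partial_Nz|^2,\qquad\beta:=\xi\ell|z|,\qquad\gamma:=\ell|z|/p.
$$
Then
\begin{equation}\label{Q1}
\frac{\cQ'}{\xi\ell^2}=\mathcal R'_\epsilon+4\lambda p\,(\alpha_1^2+\alpha_2^2+\beta^2)+O(p)\big(|\nabla z|^2+\beta^2\big),
\end{equation}
where the $O(p)$ is uniform in $\lambda$ and $s$, and
$$
\mathcal R'_\epsilon:=\epsilon|\nabla'z|^2+(5+\epsilon)(\alpha_1^2+\alpha_2^2)+(1-\epsilon)\beta^2-(4+2\epsilon)\beta\alpha_2.
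$$

To expand $\cQ''$, note that $p\nabla\cdot\kappa$ and $M$ are of the form $sp^{1/4}A$, with $A$ smooth and equal on $\partial\Om$ to $\ell^2/4$ and $(2+\epsilon)\ell^2$, respectively. Moreover,
$$
\nabla(p^{1/4}A)=\tfrac14p^{-3/4}A\nabla p+O(p^{1/4}),\qquad\Delta(p^{1/4}A)=-\tfrac3{16}p^{-7/4}A\ell^2+O(p^{-3/4}).
$$
Taking the five terms of $\cQ''$ in order, we find that
\begin{equation}\label{Q2}
\frac{\cQ''}{\xi\ell^2}=\mathcal R''_\epsilon+O_\lambda(p)\big(|\nabla z|^2+\beta^2+\gamma^2\big)
\end{equation}
uniformly in $s$, where
$$
\mathcal R''_\epsilon:=\tfrac3{64}\gamma^2+\tfrac3{32}(2+\epsilon)\gamma^2-\tfrac14(2+\epsilon)\beta\gamma-\tfrac14(2+\epsilon)\gamma\alpha_2+\big(\tfrac32\gamma^2-4\gamma\alpha_1\big).
$$
For $\epsilon=0$, we can complete the squares:
\begin{align*}
\mathcal R'_0+\mathcal R''_0&=5\alpha_1^2+5\alpha_2^2+\beta^2+\tfrac{111}{64}\gamma^2-4\beta\alpha_2-\tfrac12\beta\gamma-\tfrac12\gamma\alpha_2-4\gamma\alpha_1\\
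&=\big(\beta-2\alpha_2-\tfrac14\gamma\big)^2+\big(\alpha_2-\tfrac34\gamma\big)^2+5\big(\alpha_1-\tfrac25\gamma\big)^2+\tfrac{99}{320}\gamma^2.
\end{align*}
This form is positive definite in $(\alpha_1,\alpha_2,\beta,\gamma)\in\R^4$. We fix $\epsilon>0$ so small that $\mathcal R'_\epsilon+\mathcal R''_\epsilon$ is positive definite in $(|\nabla'z|,\alpha_1,\alpha_2,\beta,\gamma)$. Its restriction to $\gamma=0$ is $\mathcal R'_\epsilon$, which is therefore positive definite in the first four variables. This also fixes $M_0$.

\medskip
\textsc{Part 3: A pointwise lower bound.} We choose the remaining parameters in the following order.
\begin{itemize}
\item By~\eqref{Q1}, there is $r_0>0$, independent of $\lambda$, such that
\begin{equation}\label{principal}
\cQ'\geq c\,\xi\big(|\nabla z|^2+\xi^2|z|^2\big)
\end{equation}
in $\{p\leq r_0\}$.
\item In $\{p\geq r_0\}\setminus\omega_0$, we have $|\nabla\psi|\geq c$. By~\eqref{M0} and Young's inequality,
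$$
\xi^{-1}\cQ'\geq c|\nabla z|^2+(c\lambda-C)\big(|\nabla\psi\cdot\nabla z|^2+|\kappa|^2|z|^2\big)
$$
in this set, with $c$ and $C$ independent of $\lambda$. We fix $\lambda$ large, so that \eqref{principal} holds in the whole of $\Om\setminus\omega_0$.
\item By~\eqref{Q1} and~\eqref{Q2}, there is $r_1>0$ such that
\begin{equation}\label{lower}
\cQ\geq c\,\xi\big(|\nabla z|^2+\xi^2|z|^2+p^{-2}|z|^2\big)
\end{equation}
in $\{p\leq r_1\}$.
\item In $\{p\geq r_1\}$, we have $cs\leq\xi\leq Cs$ and $|\cQ''|\leq C(|\nabla z|^2+s^2|z|^2)$. Hence, for large $s$, \eqref{lower} holds in $\Om\setminus\omega_0$.
\end{itemize}
In $\omega_0$, we only use that $|\cQ|\leq C(s|\nabla z|^2+s^3|z|^2)$. Since $2\xi^2/p\leq\xi^3+\xi/p^2$, we deduce from~\eqref{upper} that
\begin{equation}\label{energy}
\int_\Om\xi\big(|\nabla z|^2+\xi^2|z|^2+p^{-2}|z|^2\big)\leq C\mathsf R^2,\qquad\mathsf R:=\|f\|_\cH+e^{Cs}\|w\|_{H^1(\omega_0)}.
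\end{equation}

\medskip
\textsc{Part 4: Conclusion.} Let $W:=e^{s\varphi}w=z/p$, so that $\|W\|_\cH^2=\int_\Om|z|^2/p$. Distinguishing the cases $p\geq s^{-4/5}$ and $p\leq s^{-4/5}$, we see that
$$
p\big(\xi^3+\xi p^{-2}\big)\geq c\big(s^3p^{7/4}+sp^{-3/4}\big)\geq c\,s^{8/5}.
$$
So \eqref{energy} gives $s^{4/5}\|W\|_\cH\leq C\mathsf R$, which bounds the first term in~\eqref{carl1}.

Let $\mathsf e:=\xi|\nabla z|+\xi^2|z|+\xi|z|/p$. Since $\xi\leq Cs$, \eqref{energy} also gives $\|\mathsf e\|_\cH\leq Cs^{1/2}\mathsf R$. From $|\kappa|\leq C\xi$ and $|\nabla\kappa|\leq C\xi/p$, we get the pointwise bound
$$
|(L-\mu)W-f|+|JW-e^{s\varphi}Jw|\leq C\mathsf e.
$$
Furthermore, $(LW,W)_T$ is real and $|\mu_1|\leq\mu_2$, whence
$$
\|(L-\mu)W\|_\cH^2=\|(L-\mu_1)W\|_\cH^2+\mu_2^2\|W\|_\cH^2\geq\tfrac12\|LW\|_\cH^2.
$$
Lemma~\ref{spaces}~(c) applies to $W$, and we conclude that $\|e^{s\varphi}Jw\|_\cH\leq Cs^{1/2}\mathsf R$. This proves~\eqref{carl1}. \qed

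\section{Proof of Lemma \ref{quadratic}}\label{appC}

\textsc{Claim 1:} Let $D_1w:=w_t$, and let $D_2w,\dots,D_nw$ be the components of $\nabla^2w$, $p\nabla^3w$ and $p^2\nabla^4w$. There are functions $a_j$, smooth for small values of their last argument, such that
\begin{equation}\label{structure}
\cE[w]=a_0(t,y,Jw)+\sum_{j=1}^na_j(t,y,Jw)\,D_jw,\qquad a_1(t,y,0)=1.
\end{equation}

In this proof, $A$ stands for any smooth function of $(t,y,w,\nabla w)$. By~\eqref{chart}, $q\circ X=pA$ and $(\nabla q)\circ X=(\nabla X)^{-\top}\nabla Q=A$. Hence
$$
q_t\circ X=Q_t-X_t\cdot(\nabla q)\circ X=\big(1-\zeta-e\cdot(\nabla q)\circ X\big)w_t+A,
$$
and the coefficient of $w_t$ equals $1$ when $w=0$. By induction, for $|\alpha|\geq1$, $(D^\alpha q)\circ X$ is a sum of terms
$$
A\prod_iD^{\beta_i}w,\qquad|\beta_i|\geq2,\qquad\sum_i(|\beta_i|-1)\leq|\alpha|-1.
$$
Now, $G(q)$ is a combination of products of three factors $D^\alpha q$, with four derivatives in all. If $l\in\{0,1,2\}$ of these factors are not differentiated, we obtain terms $p^lA\prod_iD^{\beta_i}w$ with $\sum_i(|\beta_i|-1)\leq l+1$. Up to factors $A$, the possible terms are
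$$
1,\quad\nabla^2w,\quad p\nabla^3w,\quad(p\nabla^2w)\nabla^2w,\quad p^2\nabla^4w,\quad(p\nabla^2w)(p\nabla^3w),\quad(p\nabla^2w)^2\nabla^2w.
$$
All of them have the required form.

\medskip
\textsc{Claim 2:} The linearization of $\cE$ at $0$ is $\cP$.

Let $w$ be smooth and let $q^\epsilon$ correspond to $\epsilon w$. Differentiating the identity $q^\epsilon(t,\Psi+\epsilon we)=\bar Q+\epsilon(1-\zeta)w$ at interior points, we get $(\partial_\epsilon q^\epsilon|_{\epsilon=0})\circ\Psi=w$. Therefore,
$$
\frac d{d\epsilon}\cE[\epsilon w]\Big|_{\epsilon=0}=\cP w+w\,e\cdot\big(\nabla(\bar q_t+G(\bar q))\big)\circ\Psi.
$$
The last term is zero, because $\bar v\circ\Psi$ vanishes near the support of $e$.

\medskip
By the two claims and Taylor's formula, $\mathcal N[w]$ is a finite sum of terms
$$
\tilde a(t,y,Jw)\,(Jw)_i\,\tilde Dw,
$$
where $\tilde a$ is smooth and $\tilde Dw$ is one of the $D_jw$ or a component of $Jw$. By Lemma~\ref{spaces}~(a),
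$$
\sup_I\|Jw\|_k+\|\tilde Dw\|_{L^2(I;E_k)}\leq C\|w\|_{W_k(I)}.
$$
Since $E_k\subset L^\infty(\Om)$, only small values of $Jw$ occur, and the functions $\tilde a$ can be cut off. The estimate now follows from Lemma~\ref{spaces}~(b), by taking the differences one factor at a time. \qed

\begin{thebibliography}{99}

\bibitem{ATF} V.~M. Alekseev, V.~M. Tikhomirov and S.~V. Fomin, \emph{Optimal Control}, Consultants Bureau, New York, 1987.

\bibitem{BG} M.~S. Baouendi and C.~Goulaouic, R\'egularit\'e et th\'eorie spectrale pour une classe d'op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Arch. Rational Mech. Anal.} 34 (1969).

\bibitem{BFS} J.~A. B\'arcena-Petisco, E.~Fern\'andez-Cara and D.~A. Souza, Exact controllability to the trajectories of the one-phase Stefan problem, arXiv:2204.04750.

\bibitem{BCG} K.~Beauchard, P.~Cannarsa and R.~Guglielmi, Null controllability of Grushin-type operators in dimension two, \emph{J. Eur. Math. Soc.} 16 (2014).

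\bibitem{BF} F.~Bernis and A.~Friedman, Higher order nonlinear degenerate parabolic equations, \emph{J. Differential Equations} 83 (1990).

\bibitem{CMV} P.~Cannarsa, P.~Martinez and J.~Vancostenoble, Carleman estimates for a class of degenerate parabolic operators, \emph{SIAM J. Control Optim.} 47 (2008).

\bibitem{CS} D.~Coutand and S.~Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, \emph{Arch. Ration. Mech. Anal.} 206 (2012).

\bibitem{FLTM} E.~Fern\'andez-Cara, J.~L\'imaco, Y.~Thamsten and D.~Menezes, Local null controllability of a quasi-linear system and related numerical experiments, \emph{ESAIM Control Optim. Calc. Var.} 29 (2023), Paper No.~27; arXiv:2608.19023.

\bibitem{FB} R.~Ferreira and F.~Bernis, Source-type solutions to thin-film equations in higher dimensions, \emph{European J. Appl. Math.} 8 (1997).

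\bibitem{FI} A.~V. Fursikov and O.~Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{G} B.~Geshkovski, Null-controllability of perturbed porous medium gas flow, \emph{ESAIM Control Optim. Calc. Var.} 26 (2020), Paper No.~85.

\bibitem{GM} B.~Geshkovski and D.~Maity, Control of the Stefan problem in a periodic box, arXiv:2203.03012.

\bibitem{GKO} L.~Giacomelli, H.~Kn\"upfer and F.~Otto, Smooth zero-contact-angle solutions to a thin-film equation around the steady state, \emph{J. Differential Equations} 245 (2008).

\bibitem{GO} L.~Giacomelli and F.~Otto, Rigorous lubrication approximation, \emph{Interfaces Free Bound.} 5 (2003).

\bibitem{Graves} L.~M. Graves, Some mapping theorems, \emph{Duke Math. J.} 17 (1950).

\bibitem{GK} S.~Guerrero and K.~Kassab, Carleman estimate and null controllability of a fourth order parabolic equation in dimension $N\geq2$, \emph{J. Math. Pures Appl.} 121 (2019).

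\bibitem{JW} P.~Jaming and Y.~Wang, Null-controllability of the generalized Baouendi--Grushin heat like equations, preprint, 2023.

\bibitem{John} D.~John, On uniqueness of weak solutions for the thin-film equation, \emph{J. Differential Equations} 259 (2015).

\bibitem{Koenig} A.~Koenig, Non-null-controllability of the Grushin operator in 2D, \emph{C. R. Math. Acad. Sci. Paris} 355 (2017).

\bibitem{LR} G.~Lebeau and L.~Robbiano, Contr\^ole exact de l'\'equation de la chaleur, \emph{Comm. Partial Differential Equations} 20 (1995).

\bibitem{LRR} J.~Le Rousseau and L.~Robbiano, Spectral inequality and resolvent estimate for the bi-Laplace operator, \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem{LTT} Y.~Liu, T.~Takahashi and M.~Tucsnak, Single input controllability of a simplified fluid-structure interaction model, \emph{ESAIM Control Optim. Calc. Var.} 19 (2013).

\bibitem{Marbach} F.~Marbach, Time-iteration methods for controllability, arXiv:2602.19272.

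\bibitem{MS} R.~J. McCann and C.~Seis, The spectrum of a family of fourth-order nonlinear diffusions near the global attractor, \emph{Comm. Partial Differential Equations} 40 (2015).

\bibitem{Miller} L.~Miller, A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups, \emph{Discrete Contin. Dyn. Syst. Ser. B} 14 (2010).

\bibitem{Seis} C.~Seis, The thin-film equation close to self-similarity, \emph{Anal. PDE} 11 (2018).

\bibitem{SH} N.~F. Smyth and J.~M. Hill, High-order nonlinear diffusion, \emph{IMA J. Appl. Math.} 40 (1988).

\end{thebibliography}

\end{document}
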